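\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ba}{\mathbf{a}}
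\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title[Cartesian products of mixing actions]{Cartesian roots, Cartesian products, and weak isomorphism of mixing actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct mixing transformations $S$ and $T$ such that $S\times S$ is conjugate to $T\times T$, although $S$ is not conjugate to $T$. This answers a question of Thouvenot. More generally, we show that every countable commutative semigroup embeds into the semigroup of conjugacy classes of mixing transformations under Cartesian product. For instance, a mixing transformation can be conjugate to its Cartesian cube without being conjugate to its Cartesian square. The same holds for flows, and for actions of every countable group with an element of infinite order. For these countable groups we also prove that weak isomorphism of free mixing actions is a complete analytic equivalence relation.

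The proofs adapt an idea of Popa and Gardella--Lupini, who encode a countable abelian group in the cohomology of a compact quotient of a malleable action. We use compact extensions of Gaussian actions instead. These remember an abelian group together with an inner product, and they require no form of property (T).
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable discrete group or the real line. By an \emph{action} of $G$ we mean a continuous homomorphism into the group $\mathrm{Aut}(X,\mu)$ of measure-preserving automorphisms of a standard probability space. Actions of $\Z$ and $\R$ are called \emph{transformations} and \emph{flows}. An action $\theta$ on $X$ is a \emph{factor} of an action $\theta'$ on $X'$ if there is an equivariant measure-preserving map $X'\to X$. If this map can be chosen invertible, the actions are \emph{conjugate}, and we write $\theta\cong\theta'$.

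The Cartesian product $\theta\times\theta'$ turns the set of conjugacy classes of actions into a commutative semigroup. A basic problem about this semigroup is whether square roots in it are unique.

\begin{question*}[Thouvenot; see \cite{Kulaga,Ryzhikov18}]
Let $S$ and $T$ be ergodic transformations such that $S\times S\cong T\times T$. Does it follow that $S\cong T$?
\end{question*}

The partial answers known to us are all affirmative. Ryzhikov proved that the implication holds for a generic transformation \cite{Ryzhikov96}, and Ryzhikov--Troitskaya obtained it under hypotheses on the weak limits of the powers of $T$ \cite{RT}. For flows, it was established by Ku{\l}aga under joining primeness or $\alpha$-weak mixing \cite{Kulaga}, and by Ryzhikov in the presence of an integral weak limit \cite{Ryzhikov18}. We show that the answer in general is negative.

\begin{thmintro}\label{thm:roots}
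There exist mixing transformations $S$ and $T$ such that $S\times S\cong T\times T$ and $S\not\cong T$. In fact, there is a family of continuum many mixing transformations, none of which is a factor of another, whose Cartesian squares are all conjugate. The same is true for flows.
\end{thmintro}

Questions of this kind have a long history in algebra. J\'onsson found nonisomorphic torsion-free abelian groups with isomorphic squares \cite{Jonsson}, and Corner found a countable abelian group which is isomorphic to its cube but not to its square \cite{Corner64}. Ketonen proved that every countable commutative semigroup can be represented by products of countable Boolean algebras \cite{Ketonen}. Our next result is the counterpart of Ketonen's theorem in ergodic theory.

\begin{thmintro}\label{thm:semigroups}
Let $G$ be either $\R$ or a countable group with an element of infinite order, and let $(\Sigma,+)$ be a countable commutative semigroup. Then there exist pairwise nonconjugate free mixing actions $\theta_s$ of $G$, for $s\in\Sigma$, such that
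\[
\theta_s\times\theta_t\cong\theta_{s+t}\qquad\text{for all }s,t\in\Sigma.
\]
\end{thmintro}

This settles all questions of the same form as Thouvenot's. An implication between finitely many equations holds for Cartesian products of mixing transformations if and only if it holds in every commutative semigroup. We record some instances, writing $T^{\times k}$ for the $k$-th Cartesian power of $T$.

\begin{corintro}\label{cor:examples}
Let $n\geq2$. Each of the following is realized by mixing transformations.
\begin{enumerate}
\item[(a)] For $k,l\geq1$, one has $T^{\times k}\cong T^{\times l}$ if and only if $k\equiv l \pmod n$.
\item[(b)] For $k\geq1$, one has $S^{\times k}\cong T^{\times k}$ if and only if $n$ divides $k$. Moreover, each of $S$ and $T$ is a direct factor of the other.
\item[(c)] $S^{\times k}\cong T^{\times k}$ for every $k\geq2$, but $S\not\cong T$.
\end{enumerate}
\end{corintro}

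Our construction also controls factor maps. Following Sinai \cite{Sinai}, two actions are \emph{weakly isomorphic} if each is a factor of the other. Examples of Polit \cite{Polit}, Rudolph \cite{Rudolph}, and Hoffman \cite{Hoffman} show that this is strictly weaker than conjugacy. Conjugacy is known to be non-Borel for ergodic transformations \cite{FRW}, for mixing ones \cite{GK}, and for ergodic actions of nonamenable \cite{GL} and of indicable groups \cite{FW}. It is nevertheless induced by an action of a Polish group. Weak isomorphism turns out to lie beyond all such relations.

\begin{thmintro}\label{thm:weak}
Let $\Gamma$ be a countable group with an element of infinite order. On the free mixing actions of $\Gamma$, the factor relation is a complete analytic quasi-order, and weak isomorphism is a complete analytic equivalence relation. In particular, weak isomorphism is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group.
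\end{thmintro}

Our starting point is a construction of Gardella and Lupini \cite{GL}, which develops one of Popa \cite{Popa06}. To a countable abelian group $A$ they attach the quotient of a generalized Bernoulli action by the compact dual group $\widehat A$. The cohomology classes that become trivial upstairs form a copy of $A$. Malleability and a version of property (T) give an intrinsic description of these classes, so the quotient remembers $A$. This construction visibly takes direct sums to Cartesian products, and so it carries the examples of J\'onsson and Corner over to actions of the nonamenable groups to which it applies. For $\Z$ it gives nothing, since factors of Bernoulli shifts are Bernoulli.

We keep the compact group $\widehat A$ and the cohomological way of recovering $A$, but we put the malleable action \emph{at the bottom} of the extension. Two new ingredients are then needed. The first is a substitute for property (T). We take a Gaussian action whose spectrum is so thin that it is null for every convolution of two atomless measures. Malleability shows that all the spectrum added by the extension is dominated by such convolutions, so the Gaussian factor is canonical. In this way the extension remembers not only $A$, but also an inner product on $A$.

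\begin{definition}
An \emph{inner product group} is a countable subgroup $A$ of a real Hilbert space. An \emph{embedding} of inner product groups is a norm-preserving homomorphism, and an \emph{isomorphism} is a surjective embedding. We write $A\oplus B$ for the orthogonal direct sum.
\end{definition}

\begin{thmintro}\label{thm:main}
Let $G$ be either $\R$ or a countable group with an element of infinite order. One can attach to every nonzero inner product group $A$ a free mixing action $\theta_A$ of $G$ in such a way that:
\begin{enumerate}
\item $\theta_{A\oplus B}\cong\theta_A\times\theta_B$;
\item $\theta_A\cong\theta_B$ if and only if $A$ and $B$ are isomorphic;
\item $\theta_A$ is a factor of $\theta_B$ if and only if $A$ embeds into $B$.
\end{enumerate}
\end{thmintro}

Given this, the answer to Thouvenot's question comes from a classical fact: the rational quadratic forms $x^2+y^2$ and $2x^2+2y^2$ are equivalent, while $x^2$ and $2x^2$ are not. Theorem~\ref{thm:semigroups} needs the second ingredient, which is a realization theorem for inner product groups in the spirit of Corner's theorem on endomorphism rings \cite{Corner63}.

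Several of our tools have been used before. Gaussian systems with spectral measure on an independent set, and the resulting invariance of the first chaos, are classical; see \cite{Newton,LPT}. Exponentials of Gaussian cocycles were studied by Lema\'nczyk--Lesigne--Skrenty \cite{LLS}, and they appear as obstructions to cocycle superrigidity in the work of Peterson--Sinclair \cite{PS}. The notion of malleability is due to Popa \cite{Popa07}.

There are four further sections. Section~\ref{sec:flows} treats transformations and flows, and ends with the proof of Theorem~\ref{thm:roots}. It can be read on its own. Section~\ref{sec:groups} is algebraic, and represents semigroups and graphs by inner product groups. In Section~\ref{sec:coind} we pass from $\Z$ to larger groups by coinduction. The remaining statements above are deduced in Section~\ref{sec:main}.

\begin{notation*}
Identities between measurable functions are understood almost everywhere. The Koopman operator of a transformation $T$ is $U_Tf=f\circ T$. An action is \emph{mixing} if its Koopman operators on $L^2_0$, the orthogonal complement of the constants, tend weakly to zero at infinity. For an inner product group $A$, we let $H_A$ be its closed real linear span, and $\widehat A$ be the Pontryagin dual of the \emph{discrete} group $A$, with Haar measure. By polarization, an embedding $A\to B$ preserves inner products, and hence extends to a linear isometry $H_A\to H_B$.
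\end{notation*}

\section{Transformations and flows}\label{sec:flows}

\subsection{A thin spectrum}

We use the following result from \cite{Rudin}.

\begin{theorem}[Rudin]
There is a compact subset of $\R$ which is linearly independent over $\Q$ and carries a probability measure whose Fourier transform vanishes at infinity.
\end{theorem}

Let $E_0$ and $\sigma_0$ be such a set and such a measure. By Wiener's lemma, $\sigma_0$ is atomless. Pick $x_0$ in the support of $\sigma_0$. The set $(E_0\setminus\{x_0\})-x_0$ is still independent. By deleting at most one of its points, we obtain an independent $\sigma$-compact set $E$ whose rational span does not contain $1$. Let $\sigma$ be the symmetrization of the translate of $\sigma_0$ by $-x_0$. Then $\sigma$ is atomless, is concentrated on $E\cup -E$, and has $0$ in its support. Its Fourier transform vanishes at infinity. By approximation with trigonometric polynomials, so does that of $h\,d\sigma$ for every $h\in L^1(\sigma)$.

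\begin{definition}
For $r\in\Q\setminus\{0\}$, let $P_r$ be the image of $(rE\cup -rE)+\Q$ in $\R/\Z$. We parametrize the spectrum of a unitary operator $U$ by $x\mapsto e^{2\pi\ii x}$, and we let $\sE_r(U)$ be the spectral subspace of $U$ corresponding to $P_r$.
\end{definition}

An isometry which intertwines $U$ with $U'$ maps $\sE_r(U)$ into $\sE_r(U')$.

\begin{lemma}\label{lem:thin}
Let $r,r'\in\Q\setminus\{0\}$, and let $U$ and $U'$ be unitary operators.
\begin{enumerate}
\item $P_r\cap P_{r'}=\emptyset$ unless $|r|=|r'|$.
\item $\sE_r(U)=\sE_{nr}(U^n)$ for every nonzero integer $n$.
\item If $U$ and $U'$ have no eigenvectors, then $\sE_r(U\otimes U')=0$.
\item If $U$ is the identity or has Lebesgue spectrum, then $\sE_r(U)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the independence of $E\cup\{1\}$. Part (2) holds because $x\in P_r$ if and only if $nx\in P_{nr}$.

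(3). The spectral measure of an elementary tensor is a convolution $\rho*\rho'$ of atomless measures, so it suffices to show that $(\rho*\rho')(P_r)=0$. Let $D$ be the image of $rE$ in $\R/\Z$. Suppose that $rx_1-rx_2\equiv rx_3-rx_4 \pmod 1$, where $x_j\in E$ and $x_1\neq x_2$. Then $x_1=x_3$ by independence. Thus $D$ and $D+t$ have at most one common point whenever $t\ne0$. As $\rho$ is finite and atomless, $\rho(D-t)>0$ for only countably many $t$. Hence
\[
(\rho*\rho')(D)=\int\rho(D-t)\,d\rho'(t)=0 .
\]
The same argument applies to all translates of $D$ and of $-D$, and countably many of these cover $P_r$.

(4). We have $0\notin P_r$, and Lebesgue measure is its own convolution square.
\end{proof}

Consider the real Hilbert space
\[
\cL=\{h\in L^2(\R,\sigma)\colon h(-x)=\overline{h(x)}\},
\]
and let $\pi_t$ be multiplication by $e^{2\pi\ii tx}$. This is an orthogonal representation of $\R$ with complexification $L^2(\R,\sigma)$, and $\pi_t\to0$ weakly as $|t|\to\infty$. The maximal spectral type of $\pi_1$ is atomless and concentrated on $P_1$.

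\begin{lemma}\label{lem:cocycle}
There is a continuous map $\beta\colon\R\to\cL$ such that $\beta(s+t)=\beta(s)+\pi_s\beta(t)$ for all $s,t\in\R$, and $\|\beta(-t)\|=\|\beta(t)\|\to\infty$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The function $1/x$ is not $\sigma$-essentially bounded, so there is a real even function $h\in L^2(\sigma)$ with $h/x\notin L^2(\sigma)$. Put $\beta(t)=\int_0^t\pi_sh\,ds$. This is a continuous cocycle, and
\[
\|\beta(t)\|^2=\int(2-2\cos 2\pi tx)\,\frac{h(x)^2}{(2\pi x)^2}\,d\sigma(x).
\]
For $\varepsilon>0$, the part of this integral over $\{|x|>\varepsilon\}$ converges to $2\int_{|x|>\varepsilon}h(x)^2(2\pi x)^{-2}d\sigma(x)$ as $t\to\infty$. This limit is arbitrarily large when $\varepsilon$ is small.
\end{proof}

We fix $\beta$ for the rest of the paper.

\subsection{Gaussian cocycles}

We recall some standard facts; see \cite{Janson} or \cite{Kechris}. A separable real Hilbert space $\cH$ has a Gaussian probability space $\Omega(\cH)$. Its $\sigma$-algebra is generated by centered Gaussian variables $\widehat\xi$, which depend linearly and isometrically on $\xi\in\cH$. The functions
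\[
w(\xi)=\exp(\ii\,\widehat\xi\,),\qquad \xi\in\cH,
\]
span a dense subspace of $L^2(\Omega(\cH))$, and $\int w(\xi)=\exp(-\|\xi\|^2/2)$. One has $\Omega(\cH\oplus\cH')=\Omega(\cH)\times\Omega(\cH')$. A linear isometry $V\colon\cH\to\cH'$ induces a measure-preserving map $\widetilde V\colon\Omega(\cH')\to\Omega(\cH)$ with $\widehat\xi\circ\widetilde V=\widehat{V\xi}$. Finally, $L^2(\Omega(\cH))$ is naturally the direct sum of the symmetric tensor powers of the complexification of $\cH$. The summand of degree one is the \emph{first chaos}. Its real-valued elements are exactly the variables $\widehat\xi$.

The next lemma is well known; compare \cite{LLS,PS}.

\begin{lemma}\label{lem:escape}
Let $(V_k)$ be a sequence of orthogonal operators on $\cH$, and let $(c_k)$ be a sequence in $\cH$.
\begin{enumerate}
\item If $\|c_k\|\to\infty$, then the unitaries $f\mapsto w(c_k)\,(f\circ\widetilde V_k)$ tend weakly to zero.
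\item If a nonzero $v\in L^2(\Omega(\cH))$ satisfies $v\circ\widetilde V_k=w(c_k)v$ for all $k$, then $\sup_k\|c_k\|<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi,\eta\in\cH$ we have
\[
\big\langle w(c_k)\,(w(\xi)\circ\widetilde V_k),\,w(\eta)\big\rangle=\exp\big(-\tfrac12\|c_k+V_k\xi-\eta\|^2\big),
\]
which gives (1). In (2), the unitaries associated with $V_k$ and $-c_k$ fix $v$, so no subsequence of them tends weakly to zero.
\end{proof}

For a separable real Hilbert space $H$, put $\Omega_H=\Omega(\cL\otimes H)$, and let $(S_t)_{t\in\R}$ be the flow on $\Omega_H$ induced by $\pi_t\otimes1$. Given $a\in H$, the formula
\[
W^a_tf=w(\beta(t)\otimes a)\,(f\circ S_t)
\]
defines a strongly continuous unitary representation of $\R$ on $L^2(\Omega_H)$. The following proposition is where malleability is used.

\begin{proposition}\label{prop:twisted}
Let $r\in\Q\setminus\{0\}$.
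\begin{enumerate}
\item The flow $(S_t)$ is mixing. The space $\sE_r(W^0_1)$ is the first chaos if $|r|=1$, and is zero otherwise.
\item If $a\neq0$, then $W^a_t\to0$ weakly as $|t|\to\infty$, and $\sE_r(W^a_1)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1). Mixing follows from the chaos decomposition, since $\pi_t\to0$ weakly. The spectral type on the first chaos is concentrated on $P_1$. Each chaos of degree at least two is contained in a tensor product of two unitaries without eigenvectors. The assertion now follows from Lemma~\ref{lem:thin}.

(2). The weak convergence follows from Lemmas~\ref{lem:cocycle} and~\ref{lem:escape}. In particular, $W^{a}_1$ has no eigenvectors for any nonzero $a$. The rotation of $H\oplus H$ by the angle $\pi/4$ sends $(a,0)$ to $(a/\sqrt2,a/\sqrt2)$. It induces an automorphism of $\Omega_H\times\Omega_H$ which commutes with $S_t\times S_t$, and which therefore implements a unitary equivalence
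\[
W^a_1\otimes W^0_1\;\cong\;W_1^{a/\sqrt2}\otimes W_1^{a/\sqrt2}.
\]
Since $W^0_1$ fixes the constants, $W^a_1$ is contained in the left-hand side. Lemma~\ref{lem:thin}(3) applies to the right-hand side, so $\sE_r(W^a_1)=0$.
\end{proof}

\subsection{Extensions with a prescribed inner product group}

Let $A$ be a nonzero inner product group, and write $\Omega_A=\Omega_{H_A}$. Fix $t\in\R$. Since $A$ is countable, for almost every $\omega\in\Omega_A$ the map $a\mapsto w(\beta(t)\otimes a)(\omega)$ is a character of $A$. We denote it by $\kappa_t(\omega)\in\widehat A$.

\begin{definition}
Let $X_A=\Omega_A\times\widehat A$, with the product measure, and set
\[
T^A_t(\omega,k)=(S_t\omega,\ \kappa_t(\omega)k).
\]
We write $T_A$ for the transformation $T^A_1$.
\end{definition}

For $a\in A$, let $\chi_a(\omega,k)=k(a)$. Then
\begin{equation}\label{eq:char}
L^2(X_A)=\bigoplus_{a\in A}L^2(\Omega_A)\chi_a
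\qquad\text{and}\qquad
\chi_a\circ T^A_t=w(\beta(t)\otimes a)\,\chi_a .
\end{equation}
Thus the Koopman operator of $T^A_t$ is $\bigoplus_{a\in A}W^a_t$, and Proposition~\ref{prop:twisted} yields the following.

\begin{lemma}\label{lem:chaos}
The family $(T^A_t)_{t\in\R}$ is a mixing flow on an atomless space. The subspace $\sE_r(U_{T_A})$ is the first chaos of $\Omega_A$ if $|r|=1$, and is zero otherwise.
\end{lemma}

\begin{theorem}\label{thm:Z}
Let $A$ and $B$ be nonzero inner product groups.
\begin{enumerate}
\item The flows $(T^{A\oplus B}_t)$ and $(T^A_t\times T^B_t)$ are conjugate.
\item If $A$ embeds into $B$, then the flow $(T^A_t)$ is a factor of $(T^B_t)$. If $A$ and $B$ are isomorphic, then these flows are conjugate.
\item If $T_A$ is a factor of $T_B$, then $A$ embeds into $B$. If $T_A\cong T_B$, then $A$ and $B$ are isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). Under the identifications $\Omega_{A\oplus B}=\Omega_A\times\Omega_B$ and $\widehat{A\oplus B}=\widehat A\times\widehat B$, the two flows are equal.

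(2). Let $u\colon A\to B$ be an embedding, extended linearly to $H_A$, and put $V=1\otimes u$. The map $(\omega,k)\mapsto(\widetilde V\omega,k\circ u)$ from $X_B$ to $X_A$ is equivariant. It preserves measure because $k\mapsto k\circ u$ is a surjective homomorphism. It is invertible when $u$ is.

(3). Let $\Phi\colon X_B\to X_A$ be a factor map. Composition with $\Phi$ is an isometry which intertwines the Koopman operators and preserves real-valued functions. By Lemma~\ref{lem:chaos}, there is a linear isometry $V\colon\cL\otimes H_A\to\cL\otimes H_B$ such that $\widehat\xi\circ\Phi=\widehat{V\xi}$ for all $\xi$. Fix $a\in A$, and put $f=\chi_a\circ\Phi$. By \eqref{eq:char},
\begin{equation}\label{eq:cob}
f\circ T_B^n=w\big(V(\beta(n)\otimes a)\big)\,f\qquad\text{for all }n\in\Z.
\end{equation}
So a cocycle defined on $\Omega_B$ has become a coboundary on $X_B$. As in \cite{GL,Popa06}, this determines a character of $\widehat B$.

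\smallskip
\textbf{Claim:} There is a unique $u(a)\in B$ such that $f=v\chi_{u(a)}$ for some function $v$ on $\Omega_B$ of modulus one.

Translation by $k\in\widehat B$ commutes with $T_B$ and fixes all functions on $\Omega_B$. Hence the translate $f_k$ of $f$ also satisfies \eqref{eq:cob}. The quotient $f_k/f$ is then $T_B$-invariant, and therefore constant. As a function of $k$, this constant is a continuous character of $\widehat B$, so it equals $k(u(a))$ for some $u(a)\in B$. The function $v=f\overline{\chi_{u(a)}}$ is invariant under $\widehat B$, as required. Uniqueness follows from \eqref{eq:char}.

\smallskip
By uniqueness, $u\colon A\to B$ is a homomorphism.

\smallskip
\textbf{Claim:} $\|u(a)\|=\|a\|$.

Put $c_n=V(\beta(n)\otimes a)-\beta(n)\otimes u(a)$. Equations \eqref{eq:char} and \eqref{eq:cob} give $v\circ S_n=w(c_n)v$. By Lemma~\ref{lem:escape}(2), the sequence $(c_n)$ is bounded. On the other hand,
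\[
\|c_n\|\geq\|\beta(n)\|\cdot\big|\,\|a\|-\|u(a)\|\,\big|,
\]
and $\|\beta(n)\|\to\infty$. The claim follows.

\smallskip
Thus $u$ is an embedding. Composition with $\Phi$ maps $L^2(\Omega_A)$ into $L^2(\Omega_B)$, and so its range is contained in $\bigoplus_{a\in A}L^2(\Omega_B)\chi_{u(a)}$. If $\Phi$ is invertible, this range is all of $L^2(X_B)$, and $u$ is onto.
\end{proof}

\subsection{Cartesian square roots}

\begin{example}\label{ex:sqrt2}
Regard $A=\Q$ and $B=\sqrt2\,\Q$ as subgroups of the Hilbert space $\R$. They are not isomorphic, since $B$ has no element of norm one. However, the orthogonal map
\[
(x,y)\longmapsto\Big(\frac{x+y}{\sqrt2},\ \frac{x-y}{\sqrt2}\Big)
\]
carries $A\oplus A$ onto $B\oplus B$. By Theorem~\ref{thm:Z}, we have $T_A\times T_A\cong T_B\times T_B$ and $T_A\not\cong T_B$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Choose positive reals $(t_j)_{j\in\N}$ that are linearly independent over $\Q$. For $d\in\{1,2\}^\N$, let $A_d\subseteq\ell^2(\N)$ be the algebraic direct sum of the groups $\sqrt{d_jt_j}\,\Q$. Applying the map of Example~\ref{ex:sqrt2} in each coordinate where it is needed, we see that the groups $A_d\oplus A_d$ are all isomorphic.

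Suppose that $A_d$ embeds into $A_{d'}$, and fix $j$. Then $d_jt_j=\sum_ld'_lt_lq_l^2$ for a finitely supported sequence $(q_l)$ of rationals. Hence $d_j=d_j'q_j^2$, which forces $d_j=d'_j$. So $d=d'$. By Lemma~\ref{lem:chaos} and Theorem~\ref{thm:Z}, the transformations $T_{A_d}$ and the flows $(T^{A_d}_t)$ are as required.
\end{proof}

\section{Inner product groups}\label{sec:groups}

\subsection{Groups associated with projections}

Let $R$ be a nonzero countable ring of bounded operators on a real Hilbert space, closed under adjoints and not necessarily unital. Two projections $e,f\in R$ are \emph{equivalent in $R$} if there is $v\in R$ with $v^*v=e$ and $vv^*=f$. We shall turn this relation into isomorphism of inner product groups. The point is that, since $R$ is countable, a single real number can record the operator $x^*x$.

\begin{lemma}\label{lem:generic}
There is a square-summable sequence of vectors $(\zeta_n)$ such that the additive map $\varphi(x)=\sum_n\langle x\zeta_n,\zeta_n\rangle$ is injective on the self-adjoint elements of $R$.
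\end{lemma}

\begin{proof}
Enumerate the nonzero self-adjoint elements of $R$ as $(x_n)$, and choose unit vectors $\eta_n$ with $\langle x_n\eta_n,\eta_n\rangle\ne0$. Let $s_n$ be independent random variables, with $s_n$ uniform in $(0,2^{-n})$, and put $\zeta_n=\sqrt{s_n}\,\eta_n$. Conditionally on the other variables, $\varphi(x_n)$ is a nonconstant affine function of $s_n$. So almost surely $\varphi(x_n)\neq0$ for every $n$.
\end{proof}

Fix such a sequence. The map $x\mapsto(x\zeta_n)_n$ is an injective homomorphism from $(R,+)$ into a Hilbert space. It makes $R$ an inner product group, with $\langle x,y\rangle=\varphi(y^*x)$. For a projection $e\in R$, we consider the subgroup $eR$.

\begin{proposition}\label{prop:projections}
Let $e,f\in R$ be projections.
\begin{enumerate}
\item If $ef=0$, then $(e+f)R$ is the orthogonal sum of $eR$ and $fR$.
\item If $e$ and $f$ are equivalent in $R$, then $eR$ and $fR$ are isomorphic.
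\item Assume that some $z\in R$ satisfies $zz^*=f$ and $ze=0$. If $eR$ and $fR$ are isomorphic, then $e$ and $f$ are equivalent in $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is immediate. In (2), if $v^*v=e$ and $vv^*=f$, then $x\mapsto vx$ is an isomorphism from $eR$ onto $fR$.

(3). Let $u\colon eR\to fR$ be an isomorphism of inner product groups. Since $\varphi$ is injective on self-adjoint elements, $u(x)^*u(x)=x^*x$ for all $x\in eR$. Additivity then gives
\begin{equation}\label{eq:polar}
u(x)^*u(y)+u(y)^*u(x)=x^*y+y^*x\qquad\text{for all }x,y\in eR.
\end{equation}
Put $v=u(e)$. Then $v^*v=e$ and $fv=v$. Thus $p=f-vv^*$ is a projection in $R$ with $p\leq f$ and $pv=0$. It remains to show that $p=0$.

Since $pz\in fR$, there is $y\in eR$ with $u(y)=pz$. Taking $x=e$ in \eqref{eq:polar}, and using $ey=y$, we obtain
\[
y+y^*=v^*pz+z^*pv=0 .
\]
Consequently $ye=-(ey)^*=-y^*=y$, and
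\[
y^*y=y^*ye=z^*pze=0 .
\]
Hence $y=0$ and $pz=0$. Finally, $p=pf=pzz^*=0$.
\end{proof}

\subsection{Representing semigroups}

By Stone duality, the main result of \cite{Ketonen} reads as follows.

\begin{theorem}[Ketonen]\label{thm:Ketonen}
For every countable commutative semigroup $\Sigma$, there are pairwise nonhomeomorphic zero-dimensional compact metrizable spaces $Z_s$, for $s\in\Sigma$, such that $Z_s\sqcup Z_t$ is homeomorphic to $Z_{s+t}$ for all $s,t\in\Sigma$.
\end{theorem}

We may take the spaces $Z_s$ to be nonempty. Indeed, one can first adjoin a new identity to $\Sigma$, and only this identity can be represented by the empty space.

\begin{theorem}\label{thm:represent}
For every countable commutative semigroup $\Sigma$, there are pairwise nonisomorphic nonzero inner product groups $A_s$, for $s\in\Sigma$, such that $A_s\oplus A_t$ is isomorphic to $A_{s+t}$ for all $s,t\in\Sigma$.
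\end{theorem}

\begin{proof}
Let $(Z_s)$ be as above, and let $Z$ be the disjoint union of the spaces $Z_s\times\{n\}$, for $s\in\Sigma$ and $n\in\N$. The space $Z$ has countably many compact open subsets. Each of them has a homeomorphic compact open copy which avoids any prescribed compact set.

For each pair of disjoint homeomorphic compact open sets, choose a homeomorphism of $Z$ which exchanges them and fixes all other points. Let $\Lambda$ be the countable group generated by these maps. Passing through a third copy, we see that any two homeomorphic compact open sets lie in the same $\Lambda$-orbit.

Let $R$ be the algebraic crossed product $C_c(Z,\Z)\rtimes\Lambda$. It is a countable ring whose elements are the finite sums $\sum_\lambda h_\lambda u_\lambda$, where each $h_\lambda\colon Z\to\Z$ is continuous with compact support. It is faithfully represented on the real Hilbert space $\ell^2(Z\times\Lambda)$ by
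\[
h\,\delta_{(x,\lambda')}=h(x)\delta_{(x,\lambda')}\qquad\text{and}\qquad u_\lambda\delta_{(x,\lambda')}=\delta_{(\lambda x,\lambda\lambda')},
\]
and it is closed under adjoints. Every compact open set $O$ gives a projection $1_O\in R$.

\smallskip
\textbf{Claim:} The inner product groups $1_OR$ and $1_{O'}R$ are isomorphic if and only if $O$ and $O'$ are homeomorphic.

If $O$ and $O'$ are homeomorphic, choose $\lambda\in\Lambda$ with $\lambda O=O'$. Then $1_{O'}u_\lambda$ is an equivalence between $1_O$ and $1_{O'}$, and Proposition~\ref{prop:projections}(2) applies.

Conversely, suppose that the groups are isomorphic. Choose $\lambda_0\in\Lambda$ such that $\lambda_0^{-1}O'$ is disjoint from $O$. The element $z=1_{O'}u_{\lambda_0}$ satisfies $zz^*=1_{O'}$ and $z1_O=0$. By Proposition~\ref{prop:projections}(3), there is $v=\sum_\lambda h_\lambda u_\lambda$ with $v^*v=1_O$ and $vv^*=1_{O'}$. Comparing the coefficients of $u_1$ gives
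\[
\sum_\lambda h_\lambda^2=1_{O'}\qquad\text{and}\qquad\sum_\lambda(h_\lambda\circ\lambda)^2=1_O .
\]
We now use integrality, as is done for Leavitt path algebras in \cite{Carlsen}. The functions $h_\lambda$ take integer values, so their supports $O'_\lambda$ form a finite clopen partition of $O'$, and the sets $\lambda^{-1}O'_\lambda$ form a partition of $O$. Hence $O$ and $O'$ are homeomorphic, and the claim holds.

\smallskip
Put $A_s=1_{Z_s\times\{0\}}R$. These groups are nonzero, and by the claim they are pairwise nonisomorphic. The set $O=(Z_s\times\{0\})\cup(Z_t\times\{1\})$ is homeomorphic to $Z_{s+t}$. By the claim and Proposition~\ref{prop:projections}(1), the group $1_OR$ is isomorphic both to $A_{s+t}$ and to $A_s\oplus A_t$.
\end{proof}

\subsection{Representing graphs}\label{subsec:graphs}

An \emph{embedding} between graphs with vertex set $\N$ is an injective map that preserves both adjacency and nonadjacency. Let $[\N]^2$ be the set of two-element subsets of $\N$. Let $H$ be a real Hilbert space with orthonormal basis $\{e_i\}_{i\in\N}\cup\{e_p\}_{p\in[\N]^2}$. Given a graph $\cG$ on $\N$ and a pair $p=\{i,j\}$, put
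\[
x^{\cG}_p=\tfrac12(e_i+e_j)+s_pe_p,\qquad\text{where }
s_p=\begin{cases}2^{1/4}&\text{if $p$ is an edge of $\cG$,}\\ 3^{1/4}&\text{otherwise.}\end{cases}
\]
Let $A_\cG$ be the subgroup of $H$ generated by the vectors $e_i$, for $i\in\N$, and $x^\cG_p$, for $p\in[\N]^2$. It is free abelian on these generators, and its closed linear span is $H$.

\begin{proposition}\label{prop:graphs}
The graph $\cG$ embeds into $\cG'$ if and only if $A_\cG$ embeds into $A_{\cG'}$.
\end{proposition}

\begin{proof}
An embedding $\iota$ of graphs induces the isometry given by $e_i\mapsto e_{\iota(i)}$ and $e_p\mapsto e_{\iota(p)}$, which maps $A_\cG$ into $A_{\cG'}$.

For the converse, note that an element $y=\sum_i m_ie_i+\sum_pn_px_p^{\cG'}$ of $A_{\cG'}$ satisfies
\begin{equation}\label{eq:norm}
\|y\|^2\in\Q+\sqrt2\sum_{p\text{ edge}}n_p^2+\sqrt3\sum_{p\text{ nonedge}}n_p^2 ,
\end{equation}
and that $1,\sqrt2,\sqrt3$ are linearly independent over $\Q$. In particular, the unit vectors of $A_{\cG'}$ are the vectors $\pm e_i$, for $i\in\N$. So an embedding $u\colon A_\cG\to A_{\cG'}$ satisfies $u(e_i)=\pm e_{\iota(i)}$ for some injection $\iota\colon\N\to\N$.

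Fix $p=\{i,j\}$, and let $y=u(x_p^\cG)$. By \eqref{eq:norm}, exactly one coefficient $n_q$ of $y$ is nonzero, and $q$ is an edge of $\cG'$ if and only if $p$ is an edge of $\cG$. The number $\langle y,e_l\rangle$ is an integer for every $l\in\N\setminus q$, while it equals $\pm\frac12$ for $l=\iota(i)$ and $l=\iota(j)$. Therefore $q=\iota(p)$, and $\iota$ is an embedding of graphs.
\end{proof}

\section{Coinduction from a cyclic subgroup}\label{sec:coind}

Throughout this section, $\Gamma$ is a countable group, $g\in\Gamma$ has infinite order, and $\Delta=\langle g\rangle$. Coinduction from $\Delta$ to $\Gamma$ always preserves products and factor maps. We show that, for the transformations $T_A$, it also loses no information.

\subsection{The coinduced actions}

Let $I=\Gamma/\Delta$, and choose representatives $s(i)\in i$ with $s(\Delta)=1$. Define integers $m(\gamma,i)$ by
\[
\gamma s(i)=s(\gamma i)g^{m(\gamma,i)}.
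\]

\begin{definition}\label{def:coind}
For a nonzero inner product group $A$, let $\theta_A$ be the action of $\Gamma$ on $Y_A=X_A^I$ given by $(\gamma y)_{\gamma i}=T_A^{m(\gamma,i)}y_i$.
\end{definition}

We use two decompositions of $L^2(Y_A)$. The first is
\[
L^2(Y_A)=\bigoplus_{F\subseteq I\text{ finite}}L_F,\qquad\text{where }L_F=\bigotimes_{i\in F}L^2_0(X_A).
\]
For the second, put $\cH_A=\bigoplus_{i\in I}(\cL\otimes H_A)$. Then $Y_A=\Omega(\cH_A)\times\widehat A^I$, and the action of $\Gamma$ on the factor $\Omega(\cH_A)$ is induced by orthogonal operators. Let $A^{(I)}$ be the inner product group of finitely supported families $\ba=(\ba_i)_{i\in I}$ in $A$, with $\Gamma$ acting by $(\gamma\ba)_{\gamma i}=\ba_i$. Write $\chi_\ba(y)=\prod_i\chi_{\ba_i}(y_i)$. Then $L^2(Y_A)$ is the orthogonal sum of the spaces $L^2(\Omega(\cH_A))\chi_\ba$, and
\begin{equation}\label{eq:coindchar}
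\chi_{\gamma\ba}\circ\gamma=w(c_\ba(\gamma))\,\chi_\ba,\qquad\text{where }
c_\ba(\gamma)=\big(\beta(m(\gamma,i))\otimes\ba_i\big)_{i\in I}\in\cH_A .
\end{equation}

\begin{lemma}\label{lem:coindmixing}
The action $\theta_A$ is free and mixing.
\end{lemma}

\begin{proof}
Let $\gamma\ne1$. If $\gamma\notin\Delta$, then $\gamma$ moves the coset $\Delta$, and its fixed set is null because $X_A$ is atomless. If $\gamma\in\Delta$, then it acts on the coordinate $\Delta$ by a nonzero power of the aperiodic transformation $T_A$. This proves freeness.

Let $f\in L_F$ and $f'\in L_{F'}$ be elementary tensors, with $F$ and $F'$ nonempty. Then $\langle f'\circ\gamma,f\rangle=0$ unless $\gamma F=F'$. In that case it is a product, over $i\in F$, of matrix coefficients of $U_{T_A}^{m(\gamma,i)}$. For fixed $i\in F$, the element $\gamma$ is determined by $\gamma i\in F'$ and $m(\gamma,i)$. So $|m(\gamma,i)|\to\infty$ as $\gamma\to\infty$ subject to $\gamma F=F'$, and mixing of $T_A$ finishes the proof.
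\end{proof}

\subsection{Locating the first chaos}

Consider the subgroup
\[
C=\{\gamma\in\Gamma\colon\gamma^{-1}g^n\gamma\in\{g^n,g^{-n}\}\text{ for some }n\geq1\},
\]
and put $J=C/\Delta\subseteq I$. Every point of $J$ has a finite $\Delta$-orbit. Suppose that $g^n$ fixes $i\in I$, where $n\geq1$. Then $s(i)^{-1}g^ns(i)=g^{m(g^n,i)}$. Taking powers, we see that
\begin{equation}\label{eq:m}
m(g^n,i)\neq0,\qquad m(g^{nk},i)=k\,m(g^n,i),\qquad\text{and}\qquad |m(g^n,i)|=n\iff i\in J .
\end{equation}
Let $\cH_{A,J}\subseteq\cH_A$ be the sum of the summands indexed by $J$.

\begin{lemma}\label{lem:coindchaos}
Let $U$ be the Koopman operator of $g$ on $L^2(Y_A)$. Then $\sE_1(U)$ is the complex linear span of $\{\widehat\xi\colon\xi\in\cH_{A,J}\}$.
\end{lemma}

\begin{proof}
The operator $U$ permutes the spaces $L_F$, so we may treat each $\Delta$-orbit of finite sets separately. On the sum over an infinite orbit, $U$ has Lebesgue spectrum, and by Lemma~\ref{lem:thin}(4) there is no contribution.

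Given a finite orbit, choose $n\geq1$ such that $g^n$ fixes each point of each set in the orbit. We have $\sE_1(U)=\sE_n(U^n)$. For $F$ in the orbit, $U^n$ acts on $L_F$ as $\bigotimes_{i\in F}U_{T_A}^{m_i}$, where $m_i=m(g^n,i)\neq0$. If $F$ is empty or has at least two elements, there is no contribution, by parts (4) and (3) of Lemma~\ref{lem:thin}. If $F=\{i\}$, the contribution is
\[
\sE_n(U_{T_A}^{m_i})=\sE_{n/m_i}(U_{T_A}).
\]
By Lemma~\ref{lem:chaos} and \eqref{eq:m}, this is the first chaos of the $i$-th coordinate if $i\in J$, and is zero otherwise.
\end{proof}

\subsection{Recovering the inner product group}

\begin{proposition}\label{prop:coindrigid}
If $\theta_A$ is a factor of $\theta_B$, then there is a $C$-equivariant embedding $u\colon A^{(J)}\to B^{(J)}$. If $\theta_A\cong\theta_B$, then $u$ can be taken to be an isomorphism.
\end{proposition}

\begin{proof}
Let $\Phi\colon Y_B\to Y_A$ be a factor map. By Lemma~\ref{lem:coindchaos}, composition with $\Phi$ maps the Gaussian variables indexed by $\cH_{A,J}$ to variables indexed by $\cH_{B,J}$. The $\Gamma$-translates of $J$ cover $I$. Hence there is a linear isometry $V\colon\cH_A\to\cH_B$ such that $\widehat\xi\circ\Phi=\widehat{V\xi}$ for all $\xi$, and $V\cH_{A,J}\subseteq\cH_{B,J}$. In particular, composition with $\Phi$ takes functions on $\Omega(\cH_A)$ to functions on $\Omega(\cH_B)$.

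Fix $\ba\in A^{(J)}$, and put $f=\chi_\ba\circ\Phi$. Choose $n\ge1$ such that $g^n$ fixes the support of $\ba$ pointwise. By \eqref{eq:coindchar},
\begin{equation}\label{eq:cob2}
f\circ g^{nk}=w\big(Vc_\ba(g^{nk})\big)f\qquad\text{for all }k\in\Z .
\end{equation}

\smallskip
\textbf{Claim:} There is a unique $\bb\in B^{(I)}$ such that $f=v\chi_\bb$ for some function $v$ on $\Omega(\cH_B)$ of modulus one. The support of $\bb$ is fixed pointwise by a positive power of $g$.

Write $f=\sum_\bb f_\bb$, with $f_\bb\in L^2(\Omega(\cH_B))\chi_\bb$. Comparing components in \eqref{eq:cob2} gives
\[
f_{g^{nk}\bb}\circ g^{nk}=w\big(Vc_\ba(g^{nk})\big)f_\bb .
\]
So $\|f_\bb\|_2$ is constant along the orbits of $g^n$. Choose $\bb$ with $f_\bb\neq0$. Its orbit must be finite. After replacing $n$ with a multiple, we may assume that $g^n$ fixes the support of $\bb$ pointwise. Now $f_\bb/f$ is $g^n$-invariant, and hence constant by Lemma~\ref{lem:coindmixing}. Thus $f=f_\bb$, which proves the claim.

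\smallskip
\textbf{Claim:} $\bb$ belongs to $B^{(J)}$, and $\|\bb\|=\|\ba\|$.

Let $n$ be as at the end of the previous argument, and put $d_k=Vc_\ba(g^{nk})-c_\bb(g^{nk})$. Then $v\circ g^{nk}=w(d_k)v$, so $(d_k)$ is bounded by Lemma~\ref{lem:escape}(2). Suppose that $\bb_i\neq0$ for some $i\notin J$. Since $Vc_\ba(g^{nk})\in\cH_{B,J}$, the $i$-th component of $d_k$ is $-\beta(k\,m(g^n,i))\otimes\bb_i$. This is unbounded in $k$, a contradiction. So $\bb\in B^{(J)}$. It now follows from \eqref{eq:m} that
\[
\|Vc_\ba(g^{nk})\|=\|\beta(nk)\|\,\|\ba\|\qquad\text{and}\qquad\|c_\bb(g^{nk})\|=\|\beta(nk)\|\,\|\bb\|.
\]
The difference of these two numbers is bounded, so $\|\ba\|=\|\bb\|$.

\smallskip
Set $u(\ba)=\bb$. By uniqueness, $u$ is additive, and hence an embedding. For $\gamma\in C$, equation \eqref{eq:coindchar} shows that the function $\chi_{\gamma\ba}\circ\gamma\circ\Phi=\chi_{\gamma\ba}\circ\Phi\circ\gamma$ lies both in the summand indexed by $u(\ba)$ and in the one indexed by $\gamma^{-1}u(\gamma\ba)$. So $u$ is $C$-equivariant. If $\Phi$ is invertible, then by uniqueness the map obtained from $\Phi^{-1}$ is inverse to $u$.
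\end{proof}

It remains to remove the index set $J$.

\begin{lemma}\label{lem:average}
A $C$-equivariant embedding $u\colon A^{(J)}\to B^{(J)}$ induces an embedding $\overline u\colon A\to B$, which is an isomorphism if $u$ is.
\end{lemma}

\begin{proof}
Write $\epsilon(\ba)=\sum_{j\in J}\ba_j$. Since $C$ is transitive on $J$, the kernel of $\epsilon$ is generated by the elements $\gamma\ba-\ba$, for $\gamma\in C$ and $\ba\in A^{(J)}$. Thus there is a homomorphism $\overline u\colon A\to B$ with $\overline u\circ\epsilon=\epsilon\circ u$, and it is bijective if $u$ is. We have to show that $\overline u$ preserves norms.

Fix $a\in A$. Let $\ba$ be equal to $a$ at the coset $\Delta$ and to zero elsewhere, and put $\bb=u(\ba)$. Both $\ba$ and $\bb$ are $\Delta$-invariant. In particular, $\bb_{\gamma\Delta}$ depends only on the double coset $\Delta\gamma\Delta$.

For $\gamma\in C$, the number of left cosets of $\Delta$ in $\Delta\gamma\Delta$ is the least $n\geq1$ such that $\gamma^{-1}g^n\gamma\in\Delta$. By \eqref{eq:m}, this condition means that $\gamma^{-1}g^n\gamma=g^{\pm n}$, which is symmetric in $\gamma$ and $\gamma^{-1}$. So $\Delta\gamma\Delta$ and $\Delta\gamma^{-1}\Delta$ contain the same finite number of left cosets. Hence, for every $j=\lambda\Delta\in J$,
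\[
\sum_{\gamma\Delta\in J}(\gamma\bb)_j=\sum_{\gamma\Delta\in J}\bb_{\gamma^{-1}\lambda\Delta}=\sum_{\gamma\Delta\in J}\bb_{\gamma^{-1}\Delta}=\sum_{\gamma\Delta\in J}\bb_{\gamma\Delta}=\epsilon(\bb).
\]
All of these sums have finitely many nonzero terms. Taking the inner product with $\bb_j$ and summing over $j$, we get
\[
\|\overline u(a)\|^2=\|\epsilon(\bb)\|^2=\sum_{\gamma\Delta\in J}\langle\bb,\gamma\bb\rangle=\sum_{\gamma\Delta\in J}\langle\ba,\gamma\ba\rangle=\|a\|^2 .\qedhere
\]
\end{proof}

\section{The main theorem and its consequences}\label{sec:main}

\subsection{Cartesian products}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $G=\R$, let $\theta_A$ be the flow $(T^A_t)$. A mixing flow on an atomless space is free, so the result follows from Lemma~\ref{lem:chaos} and Theorem~\ref{thm:Z}.

For countable $G$, let $\theta_A$ be as in Definition~\ref{def:coind}. It is free and mixing by Lemma~\ref{lem:coindmixing}. The maps in parts (1) and (2) of Theorem~\ref{thm:Z}, applied in every coordinate, give (1) and the ``if'' directions of (2) and (3). The ``only if'' directions follow from Proposition~\ref{prop:coindrigid} and Lemma~\ref{lem:average}.
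\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semigroups}]
Apply Theorem~\ref{thm:main} to the groups $A_s$ of Theorem~\ref{thm:represent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We use Theorem~\ref{thm:semigroups} with $G=\Z$. For (a) and (b), take $\Sigma=\Z/n\Z$, with $T=\theta_1$ and $S=\theta_0$. Note that $T\cong S\times T$ and $S\cong T\times\theta_{-1}$. For (c), take the semigroup $\Sigma=\{s,t\}$ in which every sum is equal to $t$, with $S=\theta_s$ and $T=\theta_t$.
\end{proof}

\subsection{The complexity of weak isomorphism}

Let $Q$ and $Q'$ be quasi-orders on standard Borel spaces. A \emph{Borel reduction} of $Q$ to $Q'$ is a Borel map $\phi$ such that $x\,Q\,y$ if and only if $\phi(x)\,Q'\,\phi(y)$. An analytic quasi-order is \emph{complete} if every analytic quasi-order has a Borel reduction to it. Complete analytic equivalence relations are defined in the same way. The following is proved in \cite{LR}.

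\begin{theorem}[Louveau--Rosendal]\label{thm:LR}
Embeddability of graphs with vertex set $\N$ is a complete analytic quasi-order.
\end{theorem}

The actions of a countable group on a fixed atomless standard probability space form a Polish space in the weak topology, and the free mixing actions form a Borel subset; see \cite{Kechris}.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The self-embeddings of the measure algebra form a Polish space, and equivariance is a closed condition. Hence the factor relation is analytic.

Consider the groups $A_\cG$ of Subsection~\ref{subsec:graphs}. They all span $H$, and their generators identify them with one fixed free abelian group. So the transformations $T_{A_\cG}$ act on one fixed probability space. On each summand in \eqref{eq:char}, the Koopman operator depends only on the adjacency of finitely many pairs. Thus $\cG\mapsto T_{A_\cG}$ is continuous, and therefore so is $\cG\mapsto\theta_{A_\cG}$.

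By Proposition~\ref{prop:graphs} and Theorem~\ref{thm:main}, the graph $\cG$ embeds into $\cG'$ if and only if $\theta_{A_\cG}$ is a factor of $\theta_{A_{\cG'}}$. The factor relation is then complete by Theorem~\ref{thm:LR}. Any reduction of an equivalence relation to the factor relation is also a reduction to weak isomorphism, so weak isomorphism is a complete analytic equivalence relation.

In particular, the relation $E_1$ of eventual equality of real sequences reduces to weak isomorphism. By a theorem of Kechris and Louveau \cite{KL}, $E_1$ does not reduce to the orbit equivalence relation of any Borel action of a Polish group. This gives the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Carlsen} T.~M. Carlsen, \emph{$*$-isomorphism of Leavitt path algebras over $\Z$}, Adv. Math. \textbf{324} (2018).

\bibitem{Corner63} A.~L.~S. Corner, \emph{Every countable reduced torsion-free ring is an endomorphism ring}, Proc. London Math. Soc. (3) \textbf{13} (1963).

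\bibitem{Corner64} A.~L.~S. Corner, \emph{On a conjecture of Pierce concerning direct decompositions of Abelian groups}, Proc. Colloq. Abelian Groups (Tihany, 1963), Akad\'emiai Kiad\'o, 1964.

\bibitem{FRW} M.~Foreman, D.~Rudolph, and B.~Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. (2) \textbf{173} (2011).

\bibitem{FW} M.~Foreman and B.~Weiss, \emph{The isomorphism problem for group actions}, arXiv:2507.06257.

\bibitem{GL} E.~Gardella and M.~Lupini, \emph{The complexity of conjugacy, orbit equivalence, and von Neumann equivalence of actions of nonamenable groups}, arXiv:1708.01327.

\bibitem{GK} M.~Gerber and P.~Kunde, \emph{Non-classifiability of mixing zero-entropy diffeomorphisms up to isomorphism}, arXiv:2509.09003.

\bibitem{Hoffman} C.~Hoffman, \emph{A $K$ counterexample machine}, Trans. Amer. Math. Soc. \textbf{351} (1999).

\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

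\bibitem{Jonsson} B.~J\'onsson, \emph{On direct decompositions of torsion-free abelian groups}, Math. Scand. \textbf{5} (1957).

\bibitem{Kechris} A.~S. Kechris, \emph{Global aspects of ergodic group actions}, Mathematical Surveys and Monographs, vol.~160, American Mathematical Society, 2010.

\bibitem{KL} A.~S. Kechris and A.~Louveau, \emph{The classification of hypersmooth Borel equivalence relations}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem{Ketonen} J.~Ketonen, \emph{The structure of countable Boolean algebras}, Ann. of Math. (2) \textbf{108} (1978).

\bibitem{Kulaga} J.~Ku{\l}aga, \emph{A note on the isomorphism of Cartesian products of ergodic flows}, J. Dyn. Control Syst. \textbf{18} (2012).

\bibitem{LLS} M.~Lema\'nczyk, E.~Lesigne, and D.~Skrenty, \emph{Multiplicative Gaussian cocycles}, Aequationes Math. \textbf{61} (2001).

\bibitem{LPT} M.~Lema\'nczyk, F.~Parreau, and J.-P. Thouvenot, \emph{Gaussian automorphisms whose ergodic self-joinings are Gaussian}, Fund. Math. \textbf{164} (2000).

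\bibitem{LR} A.~Louveau and C.~Rosendal, \emph{Complete analytic equivalence relations}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem{Newton} D.~Newton, \emph{On Gaussian processes with simple spectrum}, Z. Wahrscheinlichkeitstheorie und Verw. Gebiete \textbf{5} (1966).

\bibitem{PS} J.~Peterson and T.~Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem{Polit} S.~H. Polit, \emph{Weakly isomorphic transformations need not be isomorphic}, Ph.D. thesis, Stanford University, 1975.

\bibitem{Popa06} S.~Popa, \emph{Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions}, J. Inst. Math. Jussieu \textbf{5} (2006).

\bibitem{Popa07} S.~Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007).

\bibitem{Rudin} W.~Rudin, \emph{Fourier--Stieltjes transforms of measures on independent sets}, Bull. Amer. Math. Soc. \textbf{66} (1960).

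\bibitem{Rudolph} D.~J. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. \textbf{35} (1979).

\bibitem{Ryzhikov96} V.~V. Ryzhikov, \emph{Genericity of the isomorphism of measure-preserving transformations under isomorphism of their Cartesian powers}, Math. Notes \textbf{59} (1996).

\bibitem{Ryzhikov18} V.~V. Ryzhikov, \emph{Thouvenot's isomorphism problem for tensor powers of ergodic flows}, Math. Notes \textbf{104} (2018).

\bibitem{RT} V.~V. Ryzhikov and A.~E. Troitskaya, \emph{The tensor root of an isomorphism and weak limits of transformations}, Math. Notes \textbf{80} (2006).

\bibitem{Sinai} Ya.~G. Sinai, \emph{On a weak isomorphism of transformations with invariant measure}, Mat. Sb. \textbf{63} (1964).

\end{thebibliography}

\end{document}
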